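\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}

\begin{document}
\title{Renewal properties and asymptotic degeneracy\\ of the Ising model in a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the nearest neighbor Ising model in a cylinder with periodic section of area $L^{d-1}$, $d\ge3$, at any temperature below the critical one. We show that the splitting of the two largest eigenvalues of the transfer matrix is $\exp\{-\tau L^{d-1}(1+o(1))\}$, where $\tau$ is the surface tension, and that the gap to the third eigenvalue converges to the mass of the pure phases. The magnetization follows a renewal process of plus and minus intervals, and its jump at zero field is rounded as predicted by Privman and Fisher. Earlier proofs in $d\ge 3$ required very low temperature.

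\medskip\noindent
Mathematics Subject Classification: 82B20, 82B26, 60K05, 60K35.
\end{abstract}

\section{Introduction}

We study the ferromagnetic Ising model with formal hamiltonian
\begin{equation}
H(\si)=-\sum_{\langle xy\rangle}\si(x)\si(y),\qquad \si(x)\in\{-1,1\}.
\end{equation}
The sum is over nearest neighbors in the cylinder $T\times\Z$, where $T=(\Z/L\Z)^{d-1}$ and $d\ge3$. The inverse temperature $\beta$ is any number larger than the critical value $\beta_c$ of $\Z^d$, so that in $\Z^d$ there are two phases, with magnetizations $\pm m_\beta$. The cylinder instead is one dimensional and has a single DLR measure. One expects it to break into long plus and minus intervals, separated by interfaces which cut the whole section. An interface has free energy $\tau A$, where $A=L^{d-1}$ and $\tau$ is the surface tension, so the intervals should have length about $e^{\tau A}$.

This picture can be read in the eigenvalues $\la_0>\la_1\ge\la_2\ge\dots$ of the transfer matrix. In $d=2$ Onsager's solution \cite{On} shows that $\la_1/\la_0\to1$ exponentially fast, with rate $\tau$. Kac \cite{Kac} proposed this asymptotic degeneracy as a general mechanism of phase transitions. For $d\ge3$ the theory is due to Fisher \cite{Fi} and to Privman and Fisher \cite{PF}, see also \cite{BZ,Mu}. It predicts that for all $\beta>\beta_c$:

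\begin{itemize}
\item The length $\xi_L=1/\log(\la_0/\la_1)$ grows as $e^{\tau A}$, to leading order in the exponent.
\item Only two eigenvalues become degenerate. The next one is separated from them by the inverse correlation length of the pure phases.
\item The jump of the magnetization is rounded, according to a universal function, at fields of order $1/(A\xi_L)$.
\end{itemize}

The closest rigorous work is by Borgs and Imbrie \cite{BI1,BI2}, who established this picture for large $\beta$, together with the prefactor of $\xi_L$. They use cluster expansions, and in $d\ge3$ the rigidity of the interface. No such expansion is available near $\beta_c$, where the interface in $d=3$ is believed to be rough.

Much is known by now in the whole ordered regime: coarse graining \cite{Pi,Bo05}, the Wulff construction \cite{Bo99,CP}, exponential mixing \cite{DGR} and analyticity of the magnetization \cite{DG}. For Bernoulli percolation there is also an Ornstein--Zernike theory of finite clusters \cite{AK,FH}. These results concern the bulk, or boxes with comparable sides. Transferring the mixing estimates to the cylinder produces errors $e^{-cL}$, far larger than the splitting $e^{-\tau L^{d-1}}$. To our knowledge none of the three predictions has been proved for all $\beta>\beta_c$.

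We prove all three, using an idea of Cassandro, Merola and Presutti \cite{CMP}. They study the $d=1$ Ising model with Kac potentials, which also alternates between two phases. They show that across a long interval of one phase the dependence on the two ends factorizes up to a small remainder. By separating the factorized part they create marks at which the system renews exactly. The exponentially small effect of the interfaces is then found by tilting the weights of the pieces between marks until they sum to one. The remainder need not be smaller than the effect to be computed, and this is what makes the idea suitable here. The area $A$ takes the place of the Kac range. The factorization, which in \cite{CMP} comes from Dobrushin uniqueness, will come from the random cluster representation.

Section \ref{s2} contains the definitions and Section \ref{s3} the results. The plan of the proofs is described in Section \ref{s4}. They occupy the remaining sections and three appendices.

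\section{Transfer matrix, surface tension and mass}
\label{s2}

The slice at height $t$ is $T\times\{t\}$, and $s_t\in\Om:=\{-1,1\}^T$ denotes its spin configuration. We write $\bar s=A^{-1}\sum_xs(x)$. The transfer matrix
\begin{equation}
\mathcal T(s,s')=\exp\Big\{\beta\sum_{x}s(x)s'(x)+\frac\beta2\sum_{\langle xy\rangle}[s(x)s(y)+s'(x)s'(y)]\Big\}
\end{equation}
is symmetric and positive definite. Let $\psi$ be its positive unit eigenvector. Under the DLR measure $\mu$ of the cylinder, $(s_t)$ is the stationary Markov chain with transition matrix and invariant law
\begin{equation}
P(s,s')=\frac{\mathcal T(s,s')\psi(s')}{\la_0\psi(s)},\qquad \pi(s)=\psi(s)^2 .
\end{equation}
$P$ is self-adjoint in $L^2(\pi)$, with eigenvalues $\la_i/\la_0>0$. It commutes with the spin flip, so its eigenfunctions can be taken even or odd.

\medskip\noindent
{\bf Definition.} [Surface tension] Let $Z^{++}_{L,M}$ and $Z^{+-}_{L,M}$ be the partition functions of the slices $1,\dots,M-1$ with $s_0\equiv1$ and with $s_M\equiv1$, respectively $s_M\equiv-1$. We set
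\begin{equation}
\label{tau}
\epsilon_{L,M}=\frac{Z^{+-}_{L,M}}{Z^{++}_{L,M}},\qquad \tau_M=-\lim_{L\to\infty}\frac{\log\epsilon_{L,M}}{L^{d-1}},\qquad\tau=\lim_{M\to\infty}\tau_M .
\end{equation}
The sequence $\tau_M$ is non increasing and $\tau_1=2\beta$. At fixed $M$ the lateral boundary conditions do not affect $\tau_M$. With Dobrushin boundary conditions the two limits can be taken in either order \cite{BLP,MMR}. Thus $\tau$ is the usual surface tension in a coordinate direction (multiplied by $\beta$). It is positive for $\beta>\beta_c$ \cite{LP}.

\medskip\noindent
{\bf Definition.} [Mass] Let $\langle\cdot\rangle^+$ be the plus state in $\Z^d$ and $G(z)=\langle\si(0)\si(z)\rangle^+-m_\beta^2$. We set
\begin{equation}
\kappa=-\lim_{t\to\infty}\frac1t\log G(te_d).
\end{equation}
By reflection positivity the limit exists and $0\le G(z)\le e^{-\kappa|z_i|}$ for every coordinate $i$. It is finite, and it is positive by \cite{DGR}.

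\medskip
The constants $c,C>0$ depend only on $d$ and $\beta$ and may change from line to line. $L$ is always assumed large enough.

\section{Main results}
\label{s3}

In all the statements $d\ge3$ and $\beta>\beta_c$.

\subsection{The spectrum}

\begin{thm}[Asymptotic degeneracy]
\label{T1}
The length $\xi_L=1/\log(\la_0/\la_1)$ satisfies
\begin{equation}
\label{main1}
\tau L^{d-1}-CL^{d-2}(\log L)^3\le\log\xi_L\le\tau L^{d-1}+C\log L .
\end{equation}
Moreover
\begin{equation}
\label{main2}
\lim_{L\to\infty}\log\frac{\la_0}{\la_2}=\kappa .
\end{equation}
\end{thm}

\subsection{The renewal process}

\begin{thm}[Renewal property]
\label{T2}
There is an integer $\ell\le CA$ such that $\mu$ can be realized together with a stationary, flip symmetric process $\Theta_i\in\{-1,1\}$, $i\in\Z$, with the following properties.
\begin{itemize}
\item[(a)] The points $i\ell$ at which $\Theta_i\ne\Theta_{i-1}$ form a renewal process. The distance $\mathcal L$ between successive points has mean $2\xi_L(1+O(e^{-cA}))$, and $\mathcal L/(2\xi_L)$ converges in law to an exponential variable of mean one.
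\item[(b)] $\sup_t\bE\big|\bar s_t-m_\beta\Theta_{\lfloor t/\ell\rfloor}\big|\to0$ as $L\to\infty$.
\end{itemize}
\end{thm}

It follows that the profile $r\mapsto\bar s_{\lfloor r\xi_L\rfloor}$ converges in law, in $L^1_{\rm loc}(\mathbb R)$, to the stationary process which jumps between $m_\beta$ and $-m_\beta$ at rate $1/2$.

\subsection{Rounding of the transition}

Let $m_{L,N}(h)$ be the magnetization per site in $T\times(\Z/N\Z)$ for the Gibbs weight $\exp\{-\beta H(\si)+h\sum_x\si(x)\}$.

\begin{thm}
\label{T3}
Let $L\to\infty$ and $N/\xi_L\to x\in(0,\infty]$. Then for every $y\in\mathbb R$
\begin{equation}
m_{L,N}\Big(\frac y{2m_\beta A\xi_L}\Big)\longrightarrow m_\beta\,\frac y{\sqrt{1+y^2}}\,\tanh\Big(\frac x2\sqrt{1+y^2}\Big).
\end{equation}
\end{thm}

\noindent
{\bf Remarks.}
\begin{itemize}
\item The limit in Theorem \ref{T3} is the crossover function of \cite{PF}. No assumption on the rigidity or roughness of the interface is made.
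\item We do not determine the prefactor of $\xi_L$. For large $\beta$ the ratio $\xi_L/e^{\tau A}$ is of order one \cite{BI1}, so in that regime the upper bound in \eqref{main1} is sharp up to a power of $L$.
\end{itemize}

\section{Outline of proofs}
\label{s4}

\begin{itemize}
\item Section \ref{s5} lists the estimates on the random cluster model that we need. They are derived from \cite{Pi,Bo05,DGR} in Appendices \ref{aA} and \ref{aB}.
\item In Section \ref{s6} we prove that over a length of order $A$ the transition matrix is the sum of two factorized terms, one for each phase, and of a non negative remainder of mass $e^{-cA}$.
\item In Section \ref{s7} the factorized terms become renewal marks. The eigenvalue $\la_1$ is identified by normalizing the weights of the pieces between marks. This gives a gap below $\la_1$, uniform in $L$, and Theorems \ref{T2} and \ref{T3}.
\item In Section \ref{s8} we estimate the weight of an interface by comparing the cylinder with its covers, and prove \eqref{main1}. One step is postponed to Appendix \ref{aC}.
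\item In Section \ref{s9} a second splitting of the transition matrix identifies the gap and proves \eqref{main2}.
\end{itemize}

\section{Random cluster estimates}
\label{s5}

Let $p=1-e^{-2\beta}$. Given $\si$, each edge whose endpoints have equal spins is declared open with probability $p$, independently, and all other edges are closed. We call $\bP$ the joint law of the spins and of the edge configuration $\om$, and $\phi_L$ the law of $\om$. Given $\om$, the clusters are finite and carry independent fair signs. Given $s_t$, the spins and edges above the slice $t$ are independent of the others. The random cluster measure in $\Z^d$ is denoted by $\phi$.

We use freely the FKG inequality, the domain Markov property and monotonicity in the boundary conditions, see \cite{Gr}. An edge is closed with conditional probability at least $1-p$. Distances and diameters refer to the sup norm, $\La_r(x)$ is the box of radius $r$ centered at $x$, and $\|\cdot\|$ is the total variation norm.

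The {\em slab} $(a,b]$ is the set of edges with both endpoints in $T\times[a,b]$, except those inside the slice $a$. It is {\em crossed} if it contains an open path between the slices $a$ and $b$. Let $\cD_M$ be the event that $(0,M]$ is not crossed. If $\phi^{\rm w}_{L,M}$ is the measure on $(0,M]$ with both end slices wired together, then
\begin{equation}
\label{eps}
\epsilon_{L,M}=\phi^{\rm w}_{L,M}[\cD_M].
\end{equation}
Given the edges up to height $0$, those above have a law $\phi^X$ which depends only on the partition $X$ that they induce on the slice $0$.

\subsection{Two known results}

A vertex $x$ is {\em $k$-good} if $\La_k(x)$ contains an open path of diameter at least $k$, and any two open paths of diameter at least $k$ in $\La_{3k}(x)$ are connected in $\La_{3k}(x)$. Otherwise it is {\em $k$-bad}. Pisztora's coarse graining \cite{Pi}, valid for all $\beta>\beta_c$ by \cite{Bo05}, gives for all $k$ and all boundary conditions $X$
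\begin{equation}
\label{P}
\phi^X_{\La_{6k}(x)}[x\text{ is $k$-bad}]\le Ce^{-ck}.
\end{equation}
The mixing theorem of Duminil-Copin, Goswami and Raoufi \cite{DGR} states that, for an edge $e$ at $x$, the wired and free measures satisfy
\begin{equation}
\label{M}
\phi^{1}_{\La_r(x)}[e\text{ open}]-\phi^{0}_{\La_r(x)}[e\text{ open}]\le Ce^{-cr}.
\end{equation}

\subsection{Screening and mixing}

A {\em layer} of width $r$ is either a slab of height $r$, or the set of edges between a rectangular box and its $r$-neighborhood. It has two faces. It is {\em screened} if at most one cluster of its own edges meets both faces. In that case the edges beyond one face do not affect the partition induced on the other face. We set
\[
w=6\lceil(\log L)^2\rceil .
\]

\begin{lemma}
\label{Lmix}
Let $t\ge L$.
\begin{itemize}
\item[(a)] Under any conditioning outside it, a slab of height $t$ fails to be screened with probability at most $e^{-ct}$.
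\item[(b)] For all $X,X'$, the laws of the edges above height $t$ under $\phi^X$ and $\phi^{X'}$ differ by at most $e^{-ct}$.
\item[(c)] Consider a layer of width $w$ with at most $L^{2d}$ vertices, and an event $D$ depending on the edges on one side of it (the inner side in the case of a box). Changing the conditioning on the other side changes the probability of $D$ by a factor at most $4$.
\end{itemize}
\end{lemma}

We fix $n=C_1A$, with the integer $C_1$ so large that the bound in (a) for $t=n$ is at most
\begin{equation}
\label{n}
e^{-(2\beta+1)A}.
\end{equation}
Fix an order on $T$. Let $v_t$ be the first vertex of the slice $t$ which is joined to the slice $t-n$ in $(t-n,t]$, or the first vertex of the slice if there is none. The {\em phase indicator} at height $t$ is $\zeta_t=\si(v_t)$. For $t<t'$,
\begin{equation}
\label{zeta}
\zeta_t=\zeta_{t'}\quad\text{if $(t-n,t]$ and $(t'-n,t']$ are screened and $(t-n,t']$ is crossed.}
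\end{equation}

Let $\mu^+$ be $\mu$ conditioned on $s_{-L}\equiv s_{2L}\equiv1$, and let $\mu^-$ be its spin flip.

\begin{lemma}
\label{Lloc}
Let $x,y$ have heights in $[0,L]$, and let $y-x\in\Z^d$ be a shortest representative of their difference. Up to errors $O(e^{-cL})$,
\begin{equation}
\label{loc}
\mu[\si(x)\si(y)]=m_\beta^2+G(y-x),\qquad\mu^+[\si(x)]=\bE[\zeta_0\si(x)]=m_\beta,
\end{equation}
and $\mu=\frac12(\mu^++\mu^-)$ in total variation on these heights. Moreover let $r=\lfloor L/3\rfloor$ and let $S$ be a slice at distance at most $M$ from $x$, with $M\ge L$. Then the magnetization in $\La_r(x)$ with plus spins on its boundary satisfies
\begin{equation}
\label{far}
\langle\si(x)\rangle^+_{\La_r(x)}\le\phi_L[x\text{ is connected to }S]+CMe^{-cL}.
\end{equation}
\end{lemma}

For a function $\chi$ from the cylinder to $\{0,1\}$, let $\Pi(\chi)$ be the set of edges across which it changes.

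\begin{lemma}
\label{Lcut}
There is a constant $K$ with the following property, both under $\phi_L$ and, if $a\ge12K$, under every $\phi^X$. When $(a,a+M]$ is not crossed one can choose $\chi$, equal to $0$ at heights $\le a-4K$ and to $1$ at heights $\ge a+M+4K$, so that all edges of $\Pi(\chi)$ are closed. For all $j$, the probability that the slab is not crossed and $|\Pi(\chi)|\ge j$ is at most $CAMe^{-cj}$.
\end{lemma}

Every vertical line meets $\Pi(\chi)$. Hence the slab fails to be crossed with probability at most $CAMe^{-cA}$.

\section{Factorization along plus and minus intervals}
\label{s6}

The next theorem plays the role of the factorization of the plus and minus partition functions in \cite{CMP}. We set $\ell=10n$.

\begin{thm}
\label{Tfac}
There are $0<\delta\le e^{-cA}$ and disjoint sets $\Om_+$ and $\Om_-=-\Om_+$, with $2\pi(\Om_+)\ge1-\delta$, such that
\begin{equation}
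\label{fac}
P^\ell(s,s')=a_+(s)\nu_+(s')+a_-(s)\nu_-(s')+\delta R(s,s'),\qquad\nu_\pm=\pi(\cdot\,|\,\Om_\pm).
\end{equation}
Here $R$ is a stochastic matrix which commutes with the spin flip, and
\[
a_\pm\ge0,\qquad a_-(s)=a_+(-s),\qquad a_++a_-=1-\delta,\qquad a_\pm=1-\delta\ \text{ on }\Om_\pm .
\]
Moreover $\nu_+(|\bar s-m_\beta|)\to0$ as $L\to\infty$.
\end{thm}

\begin{proof}
Let $\nu$ be the law of $\zeta_0s_0$ and $\nu'$ its spin flip. By symmetry $\zeta_0$ is a fair sign independent of $\zeta_0s_0$. Thus $2\pi=\nu+\nu'$, and $\nu$ is the law of $s_0$ given $\zeta_0=1$. Let $a(s)=\bP[\zeta_{3n}=1\,|\,s_0=s]$, so that $a(-s)=1-a(s)$.

\smallskip\noindent
{\em Step 1.} We show that, with $\eta=e^{-cA}$ for a suitable $c$, and for all $s$,
\begin{equation}
\label{tv}
\big\|P^{5n}(s,\cdot)-a(s)\nu-(1-a(s))\nu'\big\|\le\eta^2,\qquad\nu(a)\ge1-\eta^2 .
\end{equation}
By the Markov property $\nu(a)=\bP[\zeta_{3n}=\zeta_0]$. The second bound then follows from \eqref{zeta} and Lemmas \ref{Lmix}(a) and \ref{Lcut}.

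Given $s_0=s$, the edges above height $0$ have the law $\phi^X$ with $X$ wired, conditioned on the event $\mathcal N$ that no open path joins two sites of the slice $0$ with different spins. The clusters which meet that slice take their spin from $s$, and the others have independent fair signs. Closing the $A$ edges between the slices $0$ and $1$ shows that $\phi^X[\mathcal N]\ge e^{-2\beta A}$. By \eqref{n} we may therefore condition also on the screening of $(0,n]$, with an error $O(e^{-A})$. On this event $\mathcal N$ depends only on $(0,n]$. Hence, given the edges up to any height $t\ge n$, those above $t$ have a law of the form $\phi^{X'}$.

By Lemmas \ref{Lmix}(a) and \ref{Lcut}, with probability $1-O(e^{-cA})$ the slabs $(2n,3n]$ and $(4n,5n]$ are screened and $(2n,5n]$ is crossed. Take $\om$ in this event and put $V=\zeta_{5n}s_{5n}$. Then $s_{5n}=\zeta_{3n}V$, and the following holds.
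\begin{itemize}
\item The edges up to height $3n$ decide to which sites of the slice $0$ the vertex $v_{3n}$ is connected. So the law of $\zeta_{3n}$ given $\om$ is a function of these edges.
\item $V=1$ on the cluster of $v_{5n}$. The other clusters meeting the slice $5n$ do not reach height $4n$, and they have independent fair signs. So, given $\om$, $V$ is independent of $\zeta_{3n}$ and its law is a function of the edges above $4n$. The same function gives its conditional law under $\bP$ when $(4n,5n]$ is screened and crossed.
\end{itemize}
By Lemma \ref{Lmix}(b) the edges above $4n$ are, up to an error $O(e^{-cn})$, independent of those up to $3n$ and distributed according to $\phi_L$. Thus, up to $O(e^{-cA})$, $V$ has law $\nu$ and is independent of $\zeta_{3n}$. This proves \eqref{tv}.

\smallskip\noindent
{\em Step 2.} We turn \eqref{tv} into a pointwise bound. Let $\Om_+=\{a\ge1-\eta\}$. By the Markov inequality $\nu(\Om_+)\ge1-\eta$. Hence $\nu'(\Om_+)\le\eta$ and $1-\eta\le2\pi(\Om_+)\le1$. The kernel $k(s,t)=P^{5n}(s,t)/\pi(t)$ is symmetric. By \eqref{tv}, for all $s$ and all $s'\in\Om_+$,
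\[
\sum_{t\in\Om_+}\pi(t)|k(s,t)-2a(s)|\le2\eta,\qquad\sum_{t\in\Om_+}\pi(t)|k(t,s')-2|\le3\eta .
\]
If $x,y\ge0$ and $x_0,y_0\in[0,2]$ then $xy\ge x_0y_0-2|x-x_0|-2|y-y_0|$. Therefore
\[
\frac{P^\ell(s,s')}{\pi(s')}\ge\sum_{t\in\Om_+}\pi(t)k(s,t)k(t,s')\ge4a(s)\pi(\Om_+)-10\eta\ge2a(s)-12\eta .
\]
It follows that $P^\ell(s,\cdot)\ge b(s)\nu_+$ with $b(s)=\max\{a(s)-7\eta,0\}$. By symmetry $P^\ell(s,\cdot)\ge b(-s)\nu_-$, and the two measures have disjoint supports. Set $\delta=14\eta$. Since $b(s)+b(-s)\ge1-\delta$, the function
\[
a_+(s)=(1-\delta)\frac{b(s)}{b(s)+b(-s)}
\]
is at most $b(s)$. It equals $1-\delta$ on $\Om_+$, where $b(-s)=0$. This gives \eqref{fac}.

Finally $\nu((\bar s-m_\beta)^2)=\bE[\bar s_0^2]-2m_\beta\bE[\zeta_0\bar s_0]+m_\beta^2\to0$ by \eqref{loc}, and $\|\nu-\nu_+\|\le C\eta$.
\end{proof}

\section{Renewal marks and normalization of the weights}
\label{s7}

We read \eqref{fac} as a rule for going from $s_{(i-1)\ell}$ to $s_{i\ell}$. With probability $a_\pm(s_{(i-1)\ell})$ we put at $i$ a mark of sign $\pm$ and draw $s_{i\ell}$ from $\nu_\pm$. With probability $\delta$ we put no mark and use $R$. We take the stationary version of this chain and fill in the other slices with their conditional law, so that the spins have law $\mu$. This is the construction of \cite{CMP}. For Markov chains it goes back to Nummelin \cite{Nu}, and a related one for random cluster models is in \cite{OV}.

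Let $J$ be the number of steps from a mark to the next, and let $\varsigma$ be the product of their signs. The successive pairs $(J,\varsigma)$ are independent and identically distributed, and $\bE J=1/(1-\delta)$. We define the weights and their tilted sum by
\begin{equation}
\gamma_j=\bE[\varsigma\mathbf 1_{J=j}]=\delta^{j-1}\nu_+R^{j-1}(a_+-a_-),\qquad g(z)=\sum_{j\ge1}\gamma_jz^j .
\end{equation}
Then $\gamma_1=1-\delta$ and $|\gamma_j|\le\delta^{j-1}$. Also $g(1)=1-2q$, where $q=\bP[\varsigma=-1]\le\delta$.

\begin{thm}
\label{Tnorm}
The equation $g(z)=1$ has a unique solution $z_*$ in $[1,1/(8\delta)]$, and
\begin{equation}
\label{norm}
\frac\ell{\xi_L}=\log z_*=2q(1+O(\delta)),\qquad\frac{\la_2}{\la_0}\le e^{-c}.
\end{equation}
The unit eigenfunction $u$ of $P$ with eigenvalue $\la_1/\la_0$ is odd. With a suitable choice of its sign, $\pi(\bar su)\to m_\beta$.
\end{thm}

\begin{proof}
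On $[1,1/(8\delta)]$ we have $|g'(z)-1|\le4z\delta\le1/2$. So there is a unique solution, and $z_*-1=2q(1+O(\delta))$.

Let $P^\ell f=\theta f$, $f\ne0$. If $f$ is even then $\theta f=(1-\delta)\nu_+(f)+\delta Rf$. Comparing the oscillations of the two sides, either $f$ is constant or $\theta\le\delta$. If $f$ is odd then
\[
\theta f=\nu_+(f)(a_+-a_-)+\delta Rf .
\]
When $\theta\ge8\delta$ this can be iterated, and with $z=1/\theta$ it gives
\begin{equation}
\label{series}
f=\nu_+(f)\sum_{j\ge1}z^j\delta^{j-1}R^{j-1}(a_+-a_-).
\end{equation}
Thus $\nu_+(f)\ne0$. Applying $\nu_+$ we get $g(z)=1$, so $z=z_*$ and $f$ is unique up to a factor. Conversely, for $z=z_*$ the series in \eqref{series} is an odd eigenfunction. In particular $z_*>1$ and $q>0$, by the Perron--Frobenius theorem.

We have shown that $(\la_1/\la_0)^\ell=1/z_*$ and $(\la_2/\la_0)^\ell<8\delta$. Since $\ell=10C_1A$ and $\delta\le e^{-cA}$, \eqref{norm} follows. The series equals $a_+-a_-+O(\delta)$ uniformly. Hence $u-\mathbf 1_{\Om_+}+\mathbf 1_{\Om_-}\to0$ in $L^2(\pi)$, and the last claim follows from Theorem \ref{Tfac}.
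\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\Theta_i$ be the sign of the last mark at or before $i$. It changes only at marks, so its changes form a renewal process. We have $\mathcal L=\ell(J_1+\dots+J_I)$, where $I$ is the first index with $\varsigma_I=-1$. By Wald's identity and \eqref{norm},
\[
\bE\mathcal L=\frac\ell{(1-\delta)q}=2\xi_L(1+O(\delta)).
\]
The variable $I$ is geometric with parameter $q\to0$, and $\mathcal L-\ell I$ is non negative with mean $O(\delta\ell/q)$. This proves (a).

There is a mark at $i$ with probability $1-\delta$, so (b) holds at $t=i\ell$ by Theorem \ref{Tfac}. Since $\bP[\Theta_0\ne\Theta_1]\le\delta$, it follows that $\bE(\bar s_\ell-\bar s_0)^2\to0$. The spectrum of $P$ lies in $[0,1]$, so $\bE(\bar s_t-\bar s_0)^2$ increases with $t\ge0$. This gives (b) at the other heights.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Write $\xi=\xi_L$, which is at least $e^{cA}$ by \eqref{norm}, and $b=hA=y/(2m_\beta\xi)$. The partition function is $Z(y)=\la_0^N\,{\rm tr}\,P_b^N$, where
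\[
P_b=e^{b\bar s/2}Pe^{b\bar s/2}=P+\tfrac b2(\bar sP+P\bar s)+O(b^2).
\]
By the gap in \eqref{norm}, the two largest eigenvalues of $P_b$ differ by $O(b^2)$ from those of its compression to the span of $1$ and $u$. The other eigenvalues are at most $e^{-c}$. By parity and Theorem \ref{Tnorm} the compression is
\[
\begin{pmatrix}1&y/(2\xi)\\ y/(2\xi)&1-1/\xi\end{pmatrix}+o(1/\xi).
\]
Its eigenvalues are $1+(-1\pm\sqrt{1+y^2})/(2\xi)+o(1/\xi)$. The rest of the trace is at most $2^Ae^{-cN}$, which is negligible. For $x<\infty$ we obtain
\[
\frac\xi N\log\frac{Z(y)}{Z(0)}\longrightarrow\frac1x\log\frac{\cosh(\frac x2\sqrt{1+y^2})}{\cosh(x/2)} ,
\]
and for $x=\infty$ the limit is $(\sqrt{1+y^2}-1)/2$. The left side is convex in $y$, with derivative $m_{L,N}(h)/(2m_\beta)$. Hence the derivatives converge as well.
\end{proof}

\section{Statistical weight of interfaces}
\label{s8}

\begin{thm}
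\label{Tint}
We have
\begin{equation}
\label{up}
\phi_L[\cD_{2n}]\le\exp\{-\tau_{3n}A+CL^{d-2}(\log L)^3\},
\end{equation}
and, for $2L\le M\le e^{\sqrt L}$,
\begin{equation}
\label{low}
\epsilon_{L,M}\ge\tfrac12e^{-\tau_MA}.
\end{equation}
\end{thm}

\begin{proof}
For \eqref{up} we fix the trace of the interface on a thin seam and repeat it periodically. A similar gluing is used for maximal flows in \cite{RT}.

By Lemma \ref{Lcut}, outside an event of probability $e^{-2\beta A}$, on $\cD_{2n}$ we have $|\Pi(\chi)|\le CA$. The {\em seam} $W$ is the set of vertices with $x_i\in[-w-1,w+1]$ mod $L$ for some $i\le d-1$. We call its complement the {\em core}. By averaging, some horizontal translate of $W$ contains at most $N_0=CwL^{d-2}$ edges of $\Pi(\chi)$. At the price of a factor $A$ we may suppose that it is $W$ itself.

Let $\Gamma$ be the set of edges of $\Pi(\chi)$ with both endpoints in $W$. It determines $\chi$ on $W$, and it has at most $e^{CN_0\log L}$ possible values. Let $D_\Gamma$ be the event that these values of $\chi$ can be extended to the core in such a way that
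\begin{itemize}
\item $\chi=0$ at heights $\le-4K$ and $\chi=1$ at heights $\ge2n+4K$;
\item the edges of $\Pi(\chi)$ with an endpoint in the core are closed.
\end{itemize}
Then
\begin{equation}
\label{sum}
\phi_L[\cD_{2n}]\le e^{-2\beta A}+A\sum_\Gamma\phi_L[D_\Gamma].
\end{equation}
$D_\Gamma$ is a decreasing event which depends only on the box
\[
[w+1,L-w-1]^{d-1}\times[-4K,2n+4K].
\]
The $w$-neighborhood of this box does not wrap around $T$, and its height is less than $3n$.

Consider now the cylinder of side $jL$, and in it a slab of height $3n$, with wired ends, which contains the $j^{d-1}$ lifts of this neighborhood. Suppose that all the lifts of $D_\Gamma$ occur and that all the lifts of the edges of $\Gamma$ are closed. The extensions of $\chi$ to the different cores then fit together along the lifted seam, so the slab is not crossed. By Lemma \ref{Lmix}(c) each lift of $D_\Gamma$ has probability at least $\phi_L[D_\Gamma]/4$. By \eqref{eps} and the FKG inequality,
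\[
\epsilon_{jL,3n}\ge\Big(\tfrac14\phi_L[D_\Gamma](1-p)^{N_0}\Big)^{j^{d-1}} .
\]
Letting $j\to\infty$ we get $\phi_L[D_\Gamma]\le4e^{2\beta N_0-\tau_{3n}A}$. Since $\tau_{3n}\le2\beta$, \eqref{up} follows from \eqref{sum}.

For \eqref{low} we use the transfer matrix $U$ in a horizontal direction. It is positive definite, so ${\rm tr}\,U^{jL}\le({\rm tr}\,U^L)^j$. Applying this in the $d-1$ directions one after the other,
\[
Z^{+-}_{L,M}\ge(Z^{+-}_{jL,M})^{1/j^{d-1}}.
\]
For plus boundary conditions we prove in Appendix \ref{aC} the reverse bound
\begin{equation}
\label{plus}
Z^{++}_{L,M}\le2(Z^{++}_{jL,M})^{1/j^{d-1}}.
\end{equation}
Dividing and letting $j\to\infty$ we obtain \eqref{low}.
\end{proof}

\begin{proof}[Proof of \eqref{main1}]
Let $\varepsilon=\bP[\zeta_0\ne\zeta_n]$. By \eqref{n} and \eqref{zeta}, $\varepsilon\le\phi_L[\cD_{2n}]+2e^{-(2\beta+1)A}$. By the Markov property $\bE[\zeta_0\zeta_{(j+1)n}]=\pi(fP^{jn}f')$, where $f$ and $f'$ are odd and bounded by $1$. Hence
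\[
1-2(j+1)\varepsilon\le\bE[\zeta_0\zeta_{(j+1)n}]\le e^{-jn/\xi_L}.
\]
Taking $j=\lfloor1/(8\varepsilon)\rfloor$ gives $\xi_L\ge1/\varepsilon$. By \eqref{up},
\begin{equation}
\label{b1}
\log\xi_L\ge\tau_{3n}A-CL^{d-2}(\log L)^3 .
\end{equation}
Since $\tau_{3n}\ge\tau$, this is the lower bound in \eqref{main1}.

The eigenfunction $u$ is odd. So $u(s_0)u(s_{jM})$ has conditional mean zero given $\om$, unless $(0,jM]$ is crossed. By \eqref{eps} and monotonicity, each slab of height $M$ fails to be crossed with conditional probability at least $\epsilon_{L,M}$. Thus
\[
e^{-jM/\xi_L}=\bE[u(s_0)u(s_{jM})]\le\|u\|_\infty^2(1-\epsilon_{L,M})^j .
\]
Letting $j\to\infty$ gives $\xi_L\le M/\epsilon_{L,M}$. By \eqref{low},
\begin{equation}
\label{b2}
\log\xi_L\le\tau_MA+\log(2M),\qquad2L\le M\le e^{\sqrt L}.
\end{equation}

It remains to bound $\tau_M-\tau$, and this follows by comparing \eqref{b1} with \eqref{b2}. Let $t(L)=\tau_{3C_1L^{d-1}}$. With $M=3C_1L^{2(d-1)}$ the two bounds give
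\[
t(L)\le t(L^2)+CL^{-1}(\log L)^3 .
\]
Iterating along $L,L^2,L^4,\dots$ we get $t(L)\le\tau+CL^{-1}(\log L)^3$. We finally use \eqref{b2} with $M=3C_1L^{d(d-1)}$, for which $\tau_M=t(L^d)\le\tau+1/A$.
\end{proof}

\section{The third eigenvalue}
\label{s9}

To compare $\la_2$ with the bulk correlations we must exclude eigenfunctions concentrated on rare slices. The next lemma does this. It splits the transition matrix again, now with a bounded part in place of a factorized one.

\begin{lemma}
\label{Lsm}
$P^{3w}=B+R'$, where $0\le B(s,s')\le e^{(\log L)^C}\pi(s')$ and the norm of $R'$ in $L^2(\pi)$ is at most $e^{-3(\kappa+2)w}$.
\end{lemma}

\begin{proof}
Let $k=\lfloor w/20\rfloor$; good and bad refer to this scale. Let $\mathcal E$ be the event that one of the slices $w/2$ and $5w/2$ contains $j_0$ bad vertices at mutual distances larger than $12k$. By \eqref{P}, under any conditioning outside $(0,3w]$ its probability is at most $2(CAe^{-ck})^{j_0}$. We fix the constant $j_0$ so that this is at most $e^{-3(\kappa+2)w}$, and define
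\[
R'(s,s')=\bP[s_{3w}=s',\,\mathcal E\,|\,s_0=s],\qquad B=P^{3w}-R' .
\]
$\mathcal E$ is invariant under $t\to3w-t$, so $R'$ is self-adjoint, and its entries are non negative. Its norm is then the limit of $\pi((R')^{2j}1)^{1/2j}$. Since $\pi((R')^{2j}1)$ is the probability that $2j$ consecutive translates of $\mathcal E$ occur, the bound on $R'$ follows.

Outside $\mathcal E$ the slice $w/2$ has $b\le Ck^{d-1}<L$ bad vertices. Call a vertex of this slice {\em regular} if it lies in a coordinate hyperplane of the slice which contains no bad vertex. The regular vertices form a connected set, because $d-1\ge2$, and at most $b^{d-1}$ vertices are not regular. By \eqref{A0} below, all the crossings of $(0,w]$ which pass through a regular vertex belong to one cluster of that slab. Close the edges at the non regular vertices outside this cluster. Then the slab is screened. We do the same in $(2w,3w]$.

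We have closed at most $j=(\log L)^C$ edges and changed no spin. Given $\si$, this divides the probability of $\om$ by at most $(1-p)^{-j}$, and each configuration has at most $(CA)^j$ preimages. Calling $\mathcal S_1$ and $\mathcal S_3$ the events that $(0,w]$ and $(2w,3w]$ are screened, we get
\[
\pi(s)B(s,s')\le e^{(\log L)^C}\,\bP[s_0=s,\,s_{3w}=s',\,\mathcal S_1\cap\mathcal S_3].
\]
On $\mathcal S_1\cap\mathcal S_3$ at most one cluster meets both slices $0$ and $3w$, so
\[
\bP[s_0=s,s_{3w}=s'|\om]\le2\,\bP[s_0=s|\om]\,\bP[s_{3w}=s'|\om].
\]
The function $\mathbf 1_{\mathcal S_1}\bP[s_0=s|\om]$ depends only on the edges up to height $w$. The function $\mathbf 1_{\mathcal S_3}\bP[s_{3w}=s'|\om]$ depends only on those above $2w$. By Lemma \ref{Lmix}(c) the mean of their product is at most $4\pi(s)\pi(s')$.
\end{proof}

\begin{proof}[Proof of \eqref{main2}]
Let $E=\log(\la_0/\la_2)$. The eigenvalue $\la_1$ is simple and $\pi(\bar su)\ne0$, so $u$ is invariant under the translations of $T$. Expanding the function $s\mapsto s(0)$ in eigenfunctions,
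\[
\mu[\si(0)\si(te_d)]\le\pi(\bar su)^2+e^{-Et}.
\]
Let $L\to\infty$ at fixed $t$. By \eqref{loc} and Theorem \ref{Tnorm}, $G(te_d)\le\liminf e^{-Et}$. Hence $\limsup E\le\kappa$, and we may assume $E\le\kappa+1$.

Let $\mathcal V$ be the span of the first three eigenfunctions. For a unit vector $f\in\mathcal V$ write $f=P^{3w}f'$, so that $\|f'\|_2\le e^{3(\kappa+1)w}$, and put $\tilde f=Bf'$. By Lemma \ref{Lsm},
\[
\|f-\tilde f\|_2\le e^{-3w},\qquad\|\tilde f\|_\infty\le e^{(\log L)^C}.
\]
The map $f\mapsto\tilde f$ is linear and $\mathcal V$ has dimension three. We can thus choose $f$ so that $\mu^+[\tilde f(s_0)]=\mu^-[\tilde f(s_0)]=0$.

Let $0\le t\le L$. As $P\ge0$ and $\tilde f$ is close to $f$, we have $\pi(\tilde fP^t\tilde f)\ge e^{-Et}/2$. On the other hand the functions $\|\tilde f\|_\infty A\bar s\pm\tilde f$ are increasing. As in \cite{Ne}, the FKG inequality gives
\[
\big|\mu^\pm[\tilde f(s_0)\tilde f(s_t)]\big|\le\|\tilde f\|_\infty^2\sum_{x,y\in T}{\rm Cov}_{\mu^+}(s_0(x),s_t(y)).
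\]
By Lemma \ref{Lloc} each covariance is at most $e^{-\kappa t}+Ce^{-cL}$. Using the same lemma to pass from $\mu^\pm$ to $\mu$,
\[
e^{-Et}\le e^{(\log L)^C}(e^{-\kappa t}+e^{-cL}).
\]
Take $t=\lfloor c'L\rfloor$, with $c'\le1$ and $\kappa c'\le c$. Then $E\ge\kappa-(\log L)^C/L$. This completes the proof of Theorem \ref{T1}.
\end{proof}

\appendix

\section{Proof of Lemmas \ref{Lmix} and \ref{Lloc}}
\label{aA}

If $x$ is $k$-good, let $\cC_x$ be the cluster in $\La_{3k}(x)$ which contains the open paths of diameter at least $k$. It meets $\La_k(x)$. Directly from the definition, for $k$-good $x$ and $y$,
\begin{equation}
\label{A0}
\begin{gathered}
\cC_x\cap\cC_y\ne\emptyset\quad\text{if }|x-y|\le2k,\\
x\in\cC_x\quad\text{if the cluster of $x$ has diameter at least $k$.}
\end{gathered}
\end{equation}

Let $F$ be a finite set of edges and $r\le L/3$. Any conditional law on the $r$-neighborhood of $F$ lies between the free and the wired measure on that neighborhood. Monotone coupling and \eqref{M} then show that, under any two conditionings outside the neighborhood,
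\begin{equation}
\label{A1}
\text{the laws of $\om_F$ differ by at most }C|F|e^{-cr}.
\end{equation}
This also compares the cylinder with $\Z^d$, when the neighborhood does not wrap around $T$.

Consider a layer of width $r\le L$ with $N$ vertices. Its vertices at distance $\lfloor r/2\rfloor$ from the first face form a connected set, which meets every path between the faces. If they are all $\lfloor r/20\rfloor$-good then the layer is screened, by \eqref{A0}. By \eqref{P}, under any conditioning outside the layer,
\begin{equation}
\label{A2}
\text{it fails to be screened with probability at most }CNe^{-cr}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{Lmix}]
Let $r=\lfloor L/3\rfloor$.

(a) The slab contains $\lfloor t/r\rfloor$ disjoint slabs of height $r$, and it is screened if one of them is. Apply \eqref{A2} to each in turn.

(b) By \eqref{A1} and \eqref{A2} we can couple $\phi^X$ and $\phi^{X'}$ so that, with probability at least $1-e^{-cL}$, the configurations agree on $(r,2r]$ and this slab is screened. They then induce the same partition on the slice $2r$, and all later edges can be taken equal. If the attempt fails we start again from height $2r$. There are $\lfloor t/2r\rfloor$ attempts.

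(c) The argument is Alexander's \cite{Al}. Let $Q_1,Q_2$ be the laws under the two conditionings, and let $\eta$ be the configuration on the middle third of the layer. We may assume that $D$ has positive probability. By \eqref{A1} the laws of $\eta$ under $Q_1$, $Q_2$, $Q_1[\cdot|D]$ and $Q_2[\cdot|D]$ are within $o(1)$ of each other. By \eqref{A2}, $\eta$ is screened with probability $1-o(1)$. Hence there is a screened $\eta$ with
\[
Q_1[\eta]\le2Q_2[\eta],\qquad Q_2[\eta|D]\le2Q_1[\eta|D].
\]
Screening gives $Q_1[D|\eta]=Q_2[D|\eta]$. By the Bayes formula,
\[
\frac{Q_1[D]}{Q_2[D]}=\frac{Q_1[\eta]}{Q_2[\eta]}\,\frac{Q_2[\eta|D]}{Q_1[\eta|D]}\le4 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lloc}]
Let $k=\lfloor L/20\rfloor$, and call a cluster {\em large} if its diameter is at least $k$. Define $\tilde\si$ by giving the sign $+$ to the large clusters and independent fair signs to the others. The conditional law of $\tilde\si$ on a set depends only on the edges within distance $k$ of that set.

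In $\Z^d$, suppose that $x$ is $j$-good for all $j\ge k$. If its cluster has diameter at least $j\ge k$ then, by \eqref{A0}, it contains the path of diameter $j+1$ in $\La_{j+1}(x)$. So if it is large it is infinite. By \eqref{P}, $\tilde\si(x)$ agrees with the spin of the plus state, except with probability $Ce^{-cL}$.

In the cylinder, suppose that all vertices with heights in $[a,b]$ are $k$-good. This fails with probability at most $C(b-a+1)e^{-cL}$. By \eqref{A0} there is then exactly one large cluster meeting these heights, and it reaches both a height $\le a+k$ and a height $\ge b-k$. We draw three consequences, all with errors $O(e^{-cL})$.
\begin{itemize}
\item Take $[a,b]=[-n-k,L]$. Then $v_0$ is in the large cluster. So, under $\bP$, the field $\zeta_0\si$ has on the heights $[0,L]$ the law of $\tilde\si$.
\item Under $\mu^+$ the field $\si$ has the same law on these heights. Indeed by \eqref{A1} the edges within distance $3k$ of them have the law $\phi_L$. The large cluster has sign $+$, because the increasing event that $(-L,0]$ is crossed is at least as likely as under $\phi_L$.
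\item By \eqref{A1} the mean of $\tilde\si(x)$ is the same as in $\Z^d$, namely $m_\beta$. So is the mean of $\tilde\si(x)\tilde\si(y)$ if $|x-y|\le L/4$. If $|x-y|>L/4$ then \eqref{A1} shows that this mean is $m_\beta^2$, while $G(y-x)\le e^{-cL}$.
\end{itemize}
This proves \eqref{loc} and the statement on $\frac12(\mu^++\mu^-)$.

The left side of \eqref{far} is at most the wired probability in $\La_r(x)$ that the cluster of $x$ is large. By \eqref{A1} we can replace the wired measure by $\phi_L$. It remains to choose $[a,b]$ containing all heights within distance $M+k$ of $x$.
\end{proof}

\section{Proof of Lemma \ref{Lcut}}
\label{aB}

The construction follows ideas of Zhang \cite{Zh} and Tim\'ar \cite{Ti}. Good and bad refer to the scale $K$, which is fixed below. Under $\phi^X$ the clusters are those of the open edges above height $0$. In that case a vertex too low for its goodness to be defined counts as bad, and all functions are extended by $0$ to negative heights.

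\smallskip\noindent
{\em A closed surface near bad vertices.} Suppose that $(a,a+M]$ is not crossed. We first define a function $\chi_0$, constant on clusters. A cluster of diameter at least $K$ gets the value $0$ if it has a vertex at height $\le a$, and the value $1$ otherwise. In each smaller cluster we choose a vertex $x$ by a fixed rule. If $x$ is good, the cluster gets the value of $\cC_x$. If $x$ is bad, it gets $0$ or $1$ according to whether the height of $x$ is $\le a$ or not.

Then $\chi_0=0$ at heights $\le a-4K$ and $\chi_0=1$ at heights $\ge a+M+4K$. The edges of $\Pi(\chi_0)$ are closed. If all vertices at distance less than $K$ from the endpoints of an edge are good, \eqref{A0} shows that $\chi_0$ does not change across it. So every edge of $\Pi(\chi_0)$ is within distance $K$ of a bad vertex.

\smallskip\noindent
{\em Choice of a connected component.} Call two edges adjacent if they lie on a common unit square, and split $\Pi(\chi_0)$ into connected components $\Pi_i$. Each $\Pi_i$ has an even number of edges on every unit square. Modulo $2$, every cycle of the cylinder is a sum of unit squares and of a cycle in a very low slice. Hence $\Pi_i$ has an even number of edges on every cycle.

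It follows that $\Pi_i=\Pi(\chi_i)$ for a function $\chi_i$ which vanishes at heights $\le a-4K$ and is constant at heights $\ge a+M+4K$. As $\sum_i\chi_i=\chi_0$ modulo $2$, one of these constants is $1$. We take the corresponding $\chi_i$ as $\chi$.

\smallskip\noindent
{\em The Peierls bound.} Among the bad vertices within distance $K$ of $\Pi(\chi)$, choose a maximal set $Y$ with mutual distances larger than $13K$. Every edge of $\Pi(\chi)$ is within distance $14K$ of $Y$. So $Y$ is connected by steps of length at most $30K$, and $|Y|\ge|\Pi(\chi)|/(CK^d)$.

There are at most $CK^dAM(CK^d)^i$ such sets with $i$ points. The boxes $\La_{6K}(x)$, $x\in Y$, are disjoint, and they lie above height $0$ if $a\ge12K$. By \eqref{P} a given set consists of bad vertices with probability at most $(Ce^{-cK})^i$. We fix $K$ so large that $CK^d\cdot Ce^{-cK}\le1/2$, and sum over $i\ge j/(CK^d)$. \qed

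\section{Proof of \eqref{plus}}
\label{aC}

Add the factor $\exp\{h\sum_x(\si(x)-1)\}$, $h\ge0$, to the weights defining $Z^{++}_{L,M}$, and call $\langle\cdot\rangle_{L,h}$ the corresponding state. Integrating in $h$,
\begin{equation}
\label{int}
\log Z^{++}_{L,M}=c_MA+\int_0^\infty\sum_x\big(1-\langle\si(x)\rangle_{L,h}\big)\,dh .
\end{equation}
The first term is the logarithm of the weight of the all plus configuration, and $c_M$ does not depend on $L$. We claim that for all $j\ge1$ and $h\ge0$
\begin{equation}
\label{claim}
\langle\si(x)\rangle_{jL,h}\le\langle\si(x)\rangle_{L,h}+CMe^{-cL}.
\end{equation}

We regard $\langle\cdot\rangle_{L,h}$ as a state of the infinite cylinder in a field $\mathbf h\ge0$, which is $+\infty$ on the slices $0$ and $M$. Write $m_x(\mathbf h)$ for its magnetization at $x$. Let $\mathbf g$ be the field equal to $+\infty$ on the boundary of $\La_r(x)$, $r=\lfloor L/3\rfloor$, and to $0$ elsewhere. Let $S$ be the farther from $x$ of the slices $0$ and $M$; its distance from $x$ is between $L$ and $M$. Let $\mathbf h'\le\mathbf h$ be equal to $+\infty$ on $S$ and to $0$ elsewhere.

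By FKG, $\langle\si(x)\rangle_{jL,h}\le m_x(\mathbf h+\mathbf g)$. By the GHS inequality \cite{GHS} the mixed second derivatives of $m_x$ are non positive in non negative fields. Therefore
\[
m_x(\mathbf h+\mathbf g)-m_x(\mathbf h)\le m_x(\mathbf h'+\mathbf g)-m_x(\mathbf h')\le\langle\si(x)\rangle^+_{\La_r(x)}-\phi_L[x\text{ is connected to }S].
\]
Now \eqref{claim} follows from \eqref{far}.

In \eqref{int} we use \eqref{claim} for $h\le L$, and the bound $1-\langle\si(x)\rangle_{L,h}\le Ce^{-2h}$ for $h>L$. We get
\[
\log Z^{++}_{L,M}-j^{-(d-1)}\log Z^{++}_{jL,M}\le CAM^2Le^{-cL},
\]
which is less than $\log2$ for $M\le e^{\sqrt L}$. \qed

\end{document}
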